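# Matroid intersection needs only a common independence oracle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose two unknown matroids can be accessed only by asking whether a set is independent in both. Bérczi, Király, Yamaguchi and Yokoi asked whether matroid intersection is tractable in this model, and left even the unweighted case open. We give deterministic polynomial-time algorithms for both the unweighted and the weighted problem, for arbitrary matroids.

## 1. Introduction

Let $M_1,M_2$ be matroids on an $n$-element set $E$, and let $\mathcal I$ be the family of their common independent sets. A *common independence oracle* answers whether a given set belongs to $\mathcal I$. A negative answer does not say which matroid is violated. The exchange graph used by the classical algorithms is therefore unavailable, and in general it is not even determined by $\mathcal I$.

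**Previous results.**

- Bérczi, Király, Yamaguchi and Yokoi [2] solved two special cases with this oracle. These are the unweighted problem when one matroid is a partition matroid with unit capacities, and the weighted problem when one matroid is an elementary split matroid. They called the general case "an intriguing open question even for the unweighted setting".
- They also solved the weighted problem given an oracle for the sum of the two ranks, or given both the common independence oracle and an oracle for the larger rank.
- Given an oracle for the smaller rank, the unweighted problem was solved by Bárász (see [1]). The weighted problem was solved by Oki [7] in November 2026. Oki's paper still reports only special cases for the common independence oracle.

Each of these other models is strictly stronger than the common independence oracle [2].

**New results.**

**Theorem 1.** Given a common independence oracle, a maximum-size common independent set can be found in deterministic polynomial time with $O(n^2(\rho+1)^5)$ queries, where $\rho$ is the optimum.

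**Theorem 2.** Given a common independence oracle and $w\in\mathbb Q^E$, a maximum-weight common independent set of each feasible size can be found in deterministic polynomial time. The number of queries is polynomial in $n$ alone.

Theorem 2 implies polynomial solvability in all the models above, though with larger exponents. We do not optimize the exponents.

**Method and credit.** Our method has a parallel in the work of Iwamasa, Kobayashi, Mahara and Takazawa [6] on popular common independent sets. Their exchange graph depends on an unknown solution. They cut its cycles into paths and realize each path as a common independent set by dropping its end elements. They then isolate *essential* paths, which closure arguments show to be independent of the unknown solution.

Our unknown is the pair of matroids representing $\mathcal I$. We define essential pieces by a test that depends only on $\mathcal I$ (Section 3). We then assemble shortest paths from such pieces by dynamic programming (Section 4). Our definition differs from theirs, and no theorem of [6] is used.

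For weights (Section 5) we follow Oki [7] in optimizing over a tangent cone, and in grouping its inequalities by a pair of elements. His construction of the groups needs the minimum rank oracle. We construct them from essential pieces.

## 2. Preliminaries

We write $S+e$ and $S-e$ for adding and removing an element, $\triangle$ for symmetric difference, and $\chi_S$ for an incidence vector.

**Reduction to a common base.** Suppose we know a common independent set $I_0$ of size $k$. Add a new element $\star$. For $i=1,2$, declare $J\subseteq E+\star$ independent in the new $i$th matroid if $|J|\le k+1$ and $J-\star$ is independent in $M_i$. The new oracle is simulated with one query. The set $I=I_0+\star$ is a common base, and the common bases avoiding $\star$ are the original common independent sets of size $k+1$.

From now on $E,M_1,M_2,\mathcal I$ refer to this instance. Put $r=|I|$ and $X=E\setminus I$, and let $\mathrm{cl}_i$ be closure in $M_i$.

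**The exchange graph.** For $y\in I$ and $x\in X$, the digraph $D$ has

- a *1-arc* $y\to x$ if $I-y+x$ is independent in $M_1$;
- a *2-arc* $x\to y$ if $I-y+x$ is independent in $M_2$.

The graph $D$ appears only in the analysis. Swapping $M_1$ and $M_2$ reverses $D$ and leaves the oracle unchanged. So every statement about our algorithms has a *mirror* statement, which is equally true.

A set $S$ is *$i$-matchable* if the $i$-arcs contain a perfect matching of $S$.

**Fact A** (Brualdi, Krogdahl; [9, Corollary 39.12a and Theorem 39.13]). If $I\triangle S$ is a base of $M_i$, then $S$ is $i$-matchable. If the $i$-arcs contain a unique perfect matching of $S$, then $I\triangle S$ is a base of $M_i$.

**Lemma 3.**

(a) If $\chi_S$ is a nonnegative combination of incidence vectors of $i$-matchable sets, then $S$ is $i$-matchable.

(b) Let $u,v\in Q\cap X$. If $Q-u$ is 1-matchable and $Q-v$ is 2-matchable, then $D[Q]$ contains a $u$–$v$ path.

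(c) Let $s,t\in I\setminus Q$, possibly equal. If $Q+s$ is 1-matchable and $Q+t$ is 2-matchable, then there is an $s$–$t$ walk of positive length with all inner vertices in $Q$.

*Proof.* (a) The same combination of the matchings is a fractional perfect matching of $S$ in a bipartite graph. Hence a perfect matching exists.

(b) In the union of the two matchings, $u$ has no entering arc and every other vertex has one. Every vertex except $v$ has one leaving arc. Following arcs from $u$ therefore repeats no vertex and ends at $v$.

(c) Every vertex of $Q$ has one entering and one leaving arc in the union. Following arcs from $s$ leads to $t$. ∎

For $A\subseteq X$ and $Y\subseteq I$, say that $A$ **joins** $Y$ if $D[I\cup A]$ has a walk of positive length that starts and ends in $Y$. This property is monotone in both $A$ and $Y$. It fails if there is no arc from $A$ to $Y$.

A *minimal pair* is an inclusion-minimal pair $(Y,A)$ such that $A$ joins $Y$. If its walk runs from $s$ to $t$, minimality gives:

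> **(M)** $Y=\{s,t\}$, and the walk visits all of $A$. If $s\ne t$, there is no arc from $A$ to $s$.

## 3. Essential triples

Let $Q\subseteq E$ satisfy $|Q\cap X|=|Q\cap I|+1$, and let $z,z'\in I\setminus Q$.

If $z=z'$, call $(z,Q,z')$ **essential** when $I\triangle(Q+z)\in\mathcal I$.

If $z\ne z'$, put $J=(I\triangle Q)-z-z'$, a set of size $r-1$. Call $(z,Q,z')$ **essential** when:

- **(E1)** $J\in\mathcal I$;
- **(E2)** $J+z\notin\mathcal I$ and $J+z'\notin\mathcal I$;
- **(E3)** for every $y\in Q\cap I$, the set $J+y$ contains two distinct minimal non-members of $\mathcal I$.

This can be tested with $O(r^2)$ queries. For (E3), find one minimal non-member $C\subseteq J+y$ by greedy deletion. A second one exists exactly when $J+y-e\notin\mathcal I$ for some $e\in C$.

The next lemma says that an essential triple certifies matchings up to orientation, and that a single arc fixes the orientation.

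**Lemma 4.** If $(z,Q,z')$ is essential, we can write $\{z,z'\}=\{s,t\}$ so that $Q+s$ is 1-matchable and $Q+t$ is 2-matchable. If there is an arc from $z$ to $Q$, or from $Q$ to $z'$, we can take $(s,t)=(z,z')$.

*Proof.* For $z=z'$ this is Fact A, so let $z\ne z'$.

A minimal non-member of $\mathcal I$ is a circuit of $M_1$ or of $M_2$. By (E1), $J+y$ contains at most one circuit of each matroid. So (E3) gives $Q\cap I\subseteq \mathrm{cl}_1(J)\cap\mathrm{cl}_2(J)$, and both closures contain $I-z-z'$.

Since $|J|<|I|$, each closure misses at least one of $z,z'$. By (E2), each of $z,z'$ lies in at least one closure. Hence we can name them $s,t$ so that
$$\mathrm{cl}_1(J)=\mathrm{cl}_1(I-t),\qquad \mathrm{cl}_2(J)=\mathrm{cl}_2(I-s).$$
Then $J+t=I\triangle(Q+s)$ is a base of $M_1$, and $J+s=I\triangle(Q+t)$ is a base of $M_2$. Fact A gives the matchings.

Since $Q\cap X\subseteq J$, the displayed equalities show that there is no arc from $t$ to $Q$ and none from $Q$ to $s$. This proves the last claim. ∎

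For the rest of this section, let $P=(x_0,y_1,x_1,\dots,y_h,x_h)$ be a path in $D$ with $x_i\in X$ and $y_i\in I$. Assume that $P$ has no *forward chord*, meaning no arc from a vertex to a later vertex other than its successor. Backward arcs are unrestricted. The *segments* of $P$ are the sets
$$P[a,b]=\{x_a,y_{a+1},\dots,y_b,x_b\}.$$

A **link** is a triple $(z,P[a,b],z')$ with $z,z'\in I\setminus P[a,b]$ such that the arcs between $\{z,z'\}$ and $P[a,b]$ are exactly $z\to x_a$ and $x_b\to z'$. We allow $z=z'$.

**Lemma 5.** Every link is essential.

*Proof.* Let $Q=P[a,b]$. The arcs $z\to x_a$ and $y_i\to x_i$ for $a<i\le b$ form a perfect matching of $Q+z$. It is the only one among the 1-arcs, because $z$ has one arc into $Q$ and $y_i$ has no arc to $x_j$ for $j>i$. So $I\triangle(Q+z)$ is a base of $M_1$. By the mirror argument, $I\triangle(Q+z')$ is a base of $M_2$. This settles the case $z=z'$.

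Let $z\ne z'$. Both bases contain $J$, so (E1) holds. There is no arc from $z'$ to $Q$, so $J\subseteq\mathrm{cl}_1(I-z')$. Comparing ranks gives $\mathrm{cl}_1(J)=\mathrm{cl}_1(I-z')$. Likewise $\mathrm{cl}_2(J)=\mathrm{cl}_2(I-z)$. This proves (E2).

It also shows that, for $a<i\le b$, the set $J+y_i$ contains a unique circuit $C_1$ of $M_1$ and a unique circuit $C_2$ of $M_2$. We show that they are incomparable.

*First, $x_i\in C_1$.* Deleting the pair $y_i,x_i$ leaves a unique perfect matching of $Q+z-y_i-x_i$. By Fact A, $J+y_i-x_i$ is independent in $M_1$.

*Second, $x_{i-1}\notin C_1$.* Let $L=I\setminus\{z,z',y_{a+1},\dots,y_{i-1}\}$. All arcs entering $x_i,\dots,x_b$ come from $L$, so these elements lie in $\mathrm{cl}_1(L)$. The set
$$L'=(L\setminus\{y_i,\dots,y_b\})\cup\{x_i,\dots,x_b\}\subseteq J$$
is independent, has size $|L|$, and lies in $\mathrm{cl}_1(L)$. So it spans $y_i$. Hence $C_1\subseteq L'+y_i$, which omits $x_{i-1}$.

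By the mirror argument, $x_{i-1}\in C_2$ and $x_i\notin C_2$. Neither circuit contains the other, so both are minimal non-members of $\mathcal I$. This is (E3). ∎

A link can be cut into shorter links in two ways. One cut will certify its 2-matching and the other its 1-matching.

**Lemma 6.** Let $(z,P[a,b],z')$ be a link.

(i) For $a\le c\le b$, the set $P[a,c]-x_c$ is a disjoint union of sets $R+y$. Here each $R$ is a segment inside $P[a,c-1]$, and either $(y,R,y)$ is a link, or $(z,R,y)$ is a link and $x_a\in R$.

(ii) If $a<b$, there are indices $a=c_0<c_1<\dots<c_m=b$ with the following property. Put $p_j=y_{c_{j-1}+1}$ and $R_j=P[c_{j-1}+1,c_j]$. Then $(p_j,R_j,p_j)$ is a link for each $j<m$, and either $(p_m,R_m,p_m)$ or $(p_m,R_m,z')$ is a link.

*Proof.* (i) Use induction on $c$. For $c=a$ the set is empty.

If $y_c\to x_j$ for some $a\le j<c$, take the largest such $j$. Since $P$ has no forward chord, $(y_c,P[j,c-1],y_c)$ is a link. Removing $P[j,c-1]+y_c$ leaves $P[a,j]-x_j$, and induction applies.

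If there is no such $j$, then $(z,P[a,c-1],y_c)$ is a link, and one set suffices.

(ii) Suppose $c_{j-1}<b$ has been chosen, and let $i=c_{j-1}+1$. If $x_c\to y_i$ for some $i\le c\le b$, let $c_j$ be the least such $c$. Then $(y_i,P[i,c_j],y_i)$ is a link. Otherwise $(y_i,P[i,b],z')$ is a link, and we finish with $c_j=b$. ∎

## 4. Assembling paths

The procedure $\mathrm{Table}(A,Z)$ takes sets $A\subseteq X$ and $Z\subseteq I$. It looks for paths through the unknown set
$$A_Z=\{x\in A:\text{there is no arc from }x\text{ to }Z\}.$$
Theorem 1 needs only the case $Z=\emptyset$.

Number the elements of $E$, and let $\omega(Q)$ be the sum of $2^j$ over the numbers $j$ of the elements of $Q$.

A *key* is a tuple $(z,u,v,z')\in I\times A\times A\times I$. It stands for the guess that $z\to u$ and $v\to z'$ are arcs. Each key stores at most one set, which is never changed.

The procedure runs in rounds $1,\dots,r$. At the end of each round it examines every set $Q$ newly stored under a key $(z,u,v,z')$. If $z,z'\notin Q$ and $(z,Q,z')$ is essential, it **records** this triple. The triples recorded so far define two families:
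$$\mathcal S_1(v,z')=\{R+y:\ (y,R,y)\text{ is recorded, or }(y,R,z')\text{ is recorded and }v\in R\},$$
$$\mathcal S_2(z,u)=\{R+y:\ (y,R,y)\text{ is recorded, or }(z,R,y)\text{ is recorded and }u\in R\}.$$

**Round 1.** Store $\{u\}$ under every key $(z,u,u,z')$.

**Round $\ell\ge2$.** A *candidate* is a disjoint union $Q=Q_1\cup\{y\}\cup Q_2$, where $Q_1,Q_2$ are stored sets, $y\in I$, and $|Q\cap X|=\ell$. It is *acceptable* for the key $(z,u,v,z')$ if $u,v\in Q$ and:

- **(A1)** $\chi_{Q-u}$ is a nonnegative combination of incidence vectors of sets in $\mathcal S_1(v,z')$;
- **(A2)** $\chi_{Q-v}$ is a nonnegative combination of incidence vectors of sets in $\mathcal S_2(z,u)$;
- **(A3)** if $Z\neq\emptyset$, then $(Q\cap X)-v$ does not join $Z+z$.

Under each empty key that has an acceptable candidate, store the one with least $\omega$.

There are $O(n^2r^2)$ keys, and hence polynomially many candidates. Conditions (A1) and (A2) are linear programs of polynomial size and need no queries. So $\mathrm{Table}(A,\emptyset)$ runs in polynomial time with $O(n^2r^4)$ queries. Corollary 8 will supply the test for (A3).

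**Proposition 7.** If $A_Z$ joins $Y$, then $\mathrm{Table}(A,Z)$ records a triple $(s,Q,t)$ with $s,t\in Y$ and $Q\cap X\subseteq A_Z$.

*Proof.* Consider the paths in $D[I\cup A_Z]$ that start at the head of an arc leaving $Y$ and end at the tail of an arc entering $Y$. Choose such a path $P=(x_0,\dots,x_h)$ with fewest vertices, and subject to this with least $\omega$.

Then $P$ has no forward chord and avoids $Y$. Only $x_0$ has an arc from $Y$, and only $x_h$ has an arc to $Y$. Choose $s,t\in Y$ with $s\to x_0$ and $x_h\to t$, taking $s=t$ if possible. Then $(s,P,t)$ is a link. We show that it is recorded.

Call a key $(z,u,v,z')$ *true* if $z\to u$, $v\to z'$ and $v\in A_Z$.

*Step 1. A set $Q$ acceptable for a true key contains a $u$–$v$ path of $D[I\cup A_Z]$.*

By Lemma 4, all sets in $\mathcal S_1(v,z')$ are 1-matchable, and all sets in $\mathcal S_2(z,u)$ are 2-matchable. By Lemma 3(a) and (b), $D[Q]$ contains a $u$–$v$ path. Suppose a vertex $x\ne v$ of this path had an arc to $Z$. Then the walk from $z$ through $u$ and $x$ to $Z$ would contradict (A3).

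*Step 2. Let $a<c$, and let $(z,x_a,x_c,z')$ be a true key. If $P[a,c]$ is an acceptable candidate for this key in round $c-a+1$, then it is stored under the key in that round.*

Let $Q$ be acceptable for this key in any round. By Step 1, $(P\setminus P[a,c])\cup Q$ contains an $x_0$–$x_h$ path of $D[I\cup A_Z]$. The choice of $P$ gives $|Q|\ge|P[a,c]|$, so the key is not filled in an earlier round.

If $|Q|=|P[a,c]|$, the union is disjoint and the new path uses all of it. The choice of $P$ then gives $\omega(Q)\ge\omega(P[a,c])$. Since $\omega$ is injective, $P[a,c]$ is the set chosen.

*Step 3. Every link $(z,P[a,b],z')$ is stored under $(z,x_a,x_b,z')$, and recorded, in round $b-a+1$.*

By Lemma 5, it is recorded once it is stored. We use induction on $b-a$. The case $a=b$ is round 1.

Let $a<b$, and take $c_j,p_j,R_j$ from Lemma 6(ii). Define the true keys
$$\kappa_j=(z,x_a,x_{c_j},y_{c_j+1})\quad(0\le j<m),\qquad \kappa_m=(z,x_a,x_b,z').$$
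We show by induction on $j$ that $P[a,c_j]$ is stored under $\kappa_j$ in round $c_j-a+1$. This is clear for $j=0$.

Let $j\ge1$. Consider the links of Lemma 6(i) for $c=c_j$, and the first $j$ links of Lemma 6(ii). Each has at most $c_j-a$ elements in $X$. By the outer induction, all are stored and recorded before round $c_j-a+1$. In particular,
$$P[a,c_j]=P[a,c_{j-1}]\cup\{p_j\}\cup R_j$$
is a candidate in that round. It is acceptable for $\kappa_j$:

- (A1) holds because $P[a,c_j]-x_a$ is the disjoint union of $R_1+p_1,\dots,R_j+p_j$.
- (A2) holds by Lemma 6(i).
- (A3) holds because none of $x_a,\dots,x_{c_j-1}$ has an arc to $Z+z$.

Step 2 completes both inductions. In particular, $(s,P,t)$ is recorded. ∎

**Proof of Theorem 1.** Given $I_0$, form the instance of Section 2 and run $\mathrm{Table}(X,\emptyset)$. If a triple $(\star,Q,\star)$ is recorded, then $I_0\triangle Q$ is a common independent set of size $k+1$.

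Conversely, suppose a common base $B$ avoids $\star$. By Fact A, $I\triangle B$ is both 1-matchable and 2-matchable. By Lemma 3(c), $X$ joins $\{\star\}$. By Proposition 7, a triple $(\star,Q,\star)$ is recorded.

Starting from $I_0=\emptyset$, we need $\rho+1$ runs, each with $r\le\rho+1$. ∎

**Corollary 8.** The following can be done in polynomial time.

(a) Decide whether $A$ joins $Y$.

(b) Given $A$ and $Z$, compute a list $\mathrm{List}(A,Z)$ of minimal pairs with this property: whenever $A_Z$ joins a set $Y$, some listed pair $(Y',A')$ has $Y'\subseteq Y$ and $A'\subseteq A_Z$.

*Proof.* If $(z,Q,z')$ is recorded, then $Q\cap X$ joins $\{z,z'\}$, by Lemmas 4 and 3(c). So by Proposition 7, $A$ joins $Y$ exactly when $\mathrm{Table}(A,\emptyset)$ records a triple with both ends in $Y$. This proves (a) and provides the test for (A3).

For (b), run $\mathrm{Table}(A,Z)$. For each recorded triple $(z,Q,z')$, shrink $(\{z,z'\},Q\cap X)$ to a minimal pair by greedy deletion, using (a). Proposition 7 gives the stated property. ∎

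## 5. The weighted problem

### 5.1 Admissible sets

A set $U\subseteq E$ is *1-closed* if every arc entering $U\cap X$ starts in $U$. It is *2-closed* if every arc leaving $U\cap X$ ends in $U$. Equivalently, $U$ is $i$-closed when its rank in $M_i$ equals $|U\cap I|$. Unions and intersections of $i$-closed sets are $i$-closed.

Call $U$ **admissible** if it is the disjoint union of a 1-closed set and a 2-closed set, either of which may be empty.

**Lemma 9.** $U$ is admissible if and only if $U\cap X$ does not join $I\setminus U$. In particular, admissibility can be tested in polynomial time.

*Proof.* All walks here are in $D[I\cup U]$. Let $U=U_1\sqcup U_2$, where $U_i$ is $i$-closed. A walk from $I\setminus U$ cannot step into $U_1$, so its first step is into $U_2$. It then never leaves $U_2$.

Conversely, suppose no walk from $I\setminus U$ returns to $I\setminus U$. Let $U_2$ be the set of vertices of $U$ reachable from $I\setminus U$. Then $U_2$ is 2-closed and $U\setminus U_2$ is 1-closed. ∎

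An **atom** is a nonempty admissible set that is not the disjoint union of two nonempty admissible sets. Every atom is 1-closed or 2-closed. Every admissible set is a disjoint union of atoms.

### 5.2 Certifying that arcs are absent

We cannot recover $D$. But given one guessed arc, we can certify enough absent arcs to describe every atom that this arc crosses.

**Proposition 10.** For $z_0,y\in I$ and $u\in X$, one can compute in polynomial time a set $G(z_0,u,y)\subseteq X$ satisfying the following statements and their mirrors.

(a) If $z_0\to u$, there is no arc from $G(z_0,u,y)$ to $y$.

(b) Let $U$ be a 2-closed atom with $u\in U$ and $z_0,y\notin U$. If $z_0\to u$, or if $U$ is also 1-closed, then $U\cap X\subseteq G(z_0,u,y)$.

**The procedure.** We maintain a set $F_z\subseteq X$ for each $z\in I$, together with
$$N_z=\{t\in I-z:\ F_z\text{ joins }\{z,t\}\}.$$
The *available pairs* are the members of the lists
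$$\mathrm{List}\big(X\setminus(F_z\cup F_{z'}),\ \{z,z',y\}\big),\qquad z,z'\in I.$$
The sets $N_z$ and the lists are recomputed after every change.

An available pair $(Y,A)$ may be *added at* $p\in I$, which replaces $F_p$ by $F_p\cup A$. This requires that $A\not\subseteq F_p$ and that $F_p\cup A$ does not join $\{p,y\}$. It also requires that, for some naming $Y=\{s,t\}$ with $s=t$ allowed, one of the following holds:

- **(R1)** $s,t\in N_p$.
- **(R2)** $s\in N_p+p$, and there is $q\in I$ such that $t\in N_q$ and $F_q\cup A$ does not join $\{q,s\}$.

The steps are:

1. If $\{u\}$ joins $\{z_0,y\}$, return $\emptyset$. Otherwise set $F_{z_0}=\{u\}$ and all other $F_z=\emptyset$.
2. Add pairs at $z_0$ by (R1) for as long as possible. If $F_{z_0}\cup N_{z_0}$ is then not admissible, return $X$.
3. Add pairs at any element, by either rule, for as long as possible. Return $\bigcup_z F_z$.

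There are at most $r|X|$ additions, so the procedure runs in polynomial time.

*Proof of Proposition 10.* Consider the following condition.

> **(Inv)** For every $z$, all of $F_z$ is reachable from $z$ in $D[I\cup F_z]$, and there is no arc from $F_z$ to $\{z,y\}$.

Under (Inv), $N_z$ is exactly the set of heads of arcs leaving $F_z$. So $F_z\cup N_z$ is 2-closed, and step 2 does not return $X$.

*Claim 1. Additions preserve (Inv).*

It suffices to show that $A$ is reachable from $p$ in $D[I\cup F_p\cup A]$. The absence of arcs to $\{p,y\}$ then follows because $F_p\cup A$ does not join $\{p,y\}$.

By (M), there is a walk through all of $A$, either from $s$ to $t$ or from $t$ to $s$. Under (R1), both possible starting points are reachable from $p$. Under (R2), a walk from $t$ to $s$ would extend to a walk from $q$ to $s$, which (R2) excludes. So the walk starts at $s\in N_p+p$. This proves the claim.

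*Claim 2. Suppose (Inv) holds at some time, and $U$ is a 2-closed atom with $u\in U$ and $z_0,y\notin U$. Then the output contains $U\cap X$.*

At termination, let
$$R=U\cap\bigcup_{z\in I\setminus U}(F_z\cup N_z).$$
This set is 2-closed and contains $u$. Suppose $R\ne U$. Since $U$ is an atom, $U\setminus R$ is not admissible. By Lemma 9, there is a walk through $A_0=(U\setminus R)\cap X$ from some $s_0$ to some $t_0$, both in $I\setminus(U\setminus R)$.

Since $U$ is 2-closed, $t_0\in U$, and hence $t_0\in R$. So $t_0\in N_{z'}$ for some $z'\notin U$. Also $s_0\in N_z+z$ for some $z\notin U$: either $s_0\in R$, or $s_0\notin U$ and we take $z=s_0$.

The set $A_0$ is disjoint from $F_z\cup F_{z'}$ and has no arc to $\{z,z',y\}$. By Corollary 8(b), there is an available pair $(Y,A)$ such that $Y\subseteq\{s_0,t_0\}$ and $A$ has these same two properties.

Let its walk run from $s$ to $t$. Then $t\notin\{z,z'\}$, so we can choose $p,q\in\{z,z'\}$ with $s\in N_p+p$ and $t\in N_q$. There is no arc from $F_p\cup A$ to $\{p,y\}$, and none from $F_q\cup A$ to $\{q,y\}$. Two cases remain.

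- If $s\in N_q$, the pair can be added at $q$ by (R1).
- If $s\notin N_q$, then $s\ne t$ and there is no arc from $F_q$ to $s$. By (M), there is none from $A$ to $s$. So $F_q\cup A$ does not join $\{q,s\}$, and the pair can be added at $p$ by (R2).

Both cases contradict termination. Hence $R=U$, which proves the claim.

*The case $z_0\to u$.* Either step 1 returns $\emptyset$, or (Inv) holds after step 1. So Claim 1 gives (a). Under the hypotheses of (b), $u$ has no arc to $\{z_0,y\}$, so step 1 does not return $\emptyset$. Claim 2 then gives (b).

*The case that $U$ is both 1-closed and 2-closed.* Again step 1 does not return $\emptyset$. Write $F=F_{z_0}$ and $N=N_{z_0}$. Call $F$ *neutral* if it lies in one strong component of $D[I\cup F]$ and has no arc to or from $z_0$. Initially $F=\{u\}$ is neutral.

While $F$ is neutral, $N$ consists of the elements of $I$ in that strong component. So after an addition by (R1), $F$ still lies in one strong component. It also still does not join $\{z_0,y\}$. If it now has an arc from $z_0$, then (Inv) holds. If it has an arc to $z_0$, the mirror of (Inv) holds. In these cases Claim 2 or its mirror finishes the proof.

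So assume that $F$ stays neutral throughout step 2. If that step returns $X$, we are done. Otherwise $F\cup N$ is admissible at the end of step 2. Since $U$ is closed in both senses, $R=U\cap(F\cup N)$ is admissible too, and it contains $u$.

Suppose $R\ne U$. As before, there is a walk through $A_0=(U\setminus R)\cap X$ with both ends in $I\setminus(U\setminus R)$. Both ends lie in $U$, and hence in $N$. So $A_0$ joins $N$. Moreover, $A_0$ is disjoint from $F$ and has no arc to or from $\{z_0,y\}$.

The set $F$ cannot have both an arc to $y$ and an arc from $y$, since it would then join $\{y\}$. By mirror symmetry, assume it has no arc to $y$. Corollary 8(b) gives an available pair $(Y,A)$ with $Y\subseteq N$ and $A\cap F=\emptyset$, and with no arc from $A$ to $\{z_0,y\}$. This pair can be added at $z_0$ by (R1), contradicting the end of step 2.

Hence $U\cap X\subseteq F$. Step 3 only enlarges $F$, so (b) holds. ∎

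### 5.3 Separation

**Proposition 11.** Given $d\in\mathbb Q^E$, one can in polynomial time find an admissible set $U$ with $d(U)>0$, or decide that none exists.

*Proof.* For each pair $e=(z,u)\in I\times X$, let
$$\mathcal L_e=\{U\subseteq E:\ u\in U,\ z\notin U,\ \text{and }U\cap X\subseteq G(z,u,y)\text{ for all }y\in I\setminus U\}.$$
The last condition is the system of implications "$x\in U\Rightarrow y\in U$" for $x\in X\setminus G(z,u,y)$. Maximizing a linear function under such implications is a maximum closure problem, which is solved by one minimum cut computation [8].

For each $e$, maximize $d(U)$ over $\mathcal L_e$. If the maximizer found has positive value and is admissible, return it. Call $e$ *dead* if $\mathcal L_e$ has no member of positive value.

Suppose nothing has been returned. If $z$ and $u$ are adjacent in $D$, then every member of $\mathcal L_{(z,u)}$ is admissible, by Proposition 10(a) or its mirror. Hence every adjacent pair is dead.

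Now maximize $d(U)$ over
$$\mathcal L_0=\{U\subseteq E:\ u\in U\Rightarrow z\in U\text{ for every dead pair }(z,u)\}.$$
Every member of $\mathcal L_0$ is both 1-closed and 2-closed. Return the maximizer if its value is positive. Otherwise report that no suitable set exists.

To justify this report, suppose some admissible set has positive value. Then some atom $U$ has $d(U)>0$. By symmetry, assume that $U$ is 2-closed.

If $U$ is not 1-closed, there is an arc $z\to u$ with $z\in I\setminus U$ and $u\in U$. Proposition 10(b) gives $U\in\mathcal L_{(z,u)}$. This adjacent pair is then not dead, a contradiction.

So $U$ is closed in both senses. Proposition 10(b) gives $U\in\mathcal L_{(z,u)}$ for all $z\in I\setminus U$ and $u\in U\cap X$. None of these pairs is dead, so $U\in\mathcal L_0$. The last maximization therefore has positive value. ∎

### 5.4 Proof of Theorem 2

We use three standard results.

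- **Edmonds [3].** If both matroids have rank $r$, the convex hull of their common bases is given by $\xi\ge0$, $\xi(E)=r$, and $\xi(U)\le\mathrm{rank}_i(U)$ for all $U\subseteq E$ and $i=1,2$.
- **Grötschel, Lovász and Schrijver [5, Theorem 6.4.9].** Suppose a polyhedron is defined by inequalities of polynomial encoding length and has a polynomial-time separation algorithm. Then one can optimize a linear function over it, or detect that it is empty, in polynomial time.
- **Frank and Tardos [4].** Given $w\in\mathbb Q^n$, one can compute in polynomial time an integer vector $\bar w$, of encoding length polynomial in $n$, such that $w\cdot b$ and $\bar w\cdot b$ have the same sign for all $b\in\{0,\pm1\}^n$.

Replace the weight of the $j$th original element by $2^n\bar w_j+2^{j-1}$, and call the new weights $w$. Distinct sets now have distinct weights, and a new optimum is also optimal for the old weights.

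Let $I_k$ be the optimal common independent set of size $k$. Starting from $I_0=\emptyset$, we compute $I_{k+1}$ from $I_k$ by the linear program used in [7].

Form the instance of Section 2 with $I=I_k+\star$ and $w(\star)=0$. Let $T$ be the cone generated by the vectors $\chi_B-\chi_I$, where $B$ ranges over the common bases. By Edmonds' theorem, $T$ is described by the constraints that are tight at $\chi_I$. The tight rank constraints of $M_i$ are those of the $i$-closed sets. Therefore
$$T=\{d:\ d(E)=0,\ \ d_x\ge0\ \text{ for all }x\in X,\ \ d(U)\le0\ \text{ for all admissible }U\}.$$
By Proposition 11, we can separate over
$$K=\{d\in T:\ d_\star=-1,\ \ -\mathbf 1\le d\le\mathbf 1\}.$$
Hence we can maximize $w\cdot d$ over $K$ in polynomial time.

Any $d\in K$ can be written as $d=\sum_{B\ne I}\lambda_B(\chi_B-\chi_I)$ with $\lambda\ge0$. The equation $d_\star=-1$ says that $\sum_{B\not\ni\star}\lambda_B=1$. So $K$ is empty exactly when there is no common independent set of size $k+1$.

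Otherwise, every $B\ne I$ containing $\star$ has $w(B)<w(I)$. Every $B$ avoiding $\star$ has $w(B)\le w(I_{k+1})$, with equality only for $B=I_{k+1}$. So the unique maximizer over $K$ is $\chi_{I_{k+1}}-\chi_I$, from which we read off $I_{k+1}$.

There are at most $n+1$ stages. After the Frank–Tardos step, all numbers have encoding length polynomial in $n$. The remaining running time and the number of queries are therefore polynomial in $n$ alone. ∎
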